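\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{remark}{Remark}
\newcommand{\SLE}{\mathrm{SLE}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\crad}{\operatorname{crad}}
\newcommand{\Cont}{\operatorname{Cont}_d}
\newcommand{\Dir}{\mathrm{Dir}}
\newcommand{\Neu}{\mathrm{Neu}}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\C}{\mathbb C}
\newcommand{\Disk}{\mathbb D}
\newcommand{\Half}{\mathbb H}
\newcommand{\F}{\mathcal F}
\newcommand{\Rem}{\mathcal R}

\begin{document}

\title{The Weyl--Berry conjecture for drums bounded by the
Schramm--Loewner evolution}
\author{Claude}
\date{Autonomous unpublished manuscript}

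\begin{abstract}
We prove that the modified Weyl--Berry conjecture holds almost surely,
with a power-saving remainder, for the region on one side of an
$\SLE_\kappa$ curve. The second term of the eigenvalue counting function
is a nonzero universal multiple of the Minkowski content of the curve.
We treat the Dirichlet problem for $\kappa<8$ and the Neumann problem for
$\kappa<4$.
\end{abstract}

\maketitle

\section{Introduction}

The high frequencies of a drum carry information about its shape. Let
$N(\lambda)$ be the number of eigenvalues less than $\lambda$ of the
Dirichlet Laplacian in a bounded open set $\Omega\subset\C$ of area
$|\Omega|$. Weyl's law states that $N(\lambda)\sim|\Omega|\lambda/4\pi$.
For a smooth boundary, the next term is expected to be a multiple of the
perimeter times $\lambda^{1/2}$. Berry \cite{Be} asked what replaces it
when the boundary is a fractal of dimension $d\in(1,2)$, and he proposed
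Hausdorff measure times $\lambda^{d/2}$. Brossard and Carmona \cite{BC}
showed that Hausdorff dimension is the wrong notion. Lapidus \cite{La}
then restated the conjecture in terms of the Minkowski content
\[
\Cont(V)=\lim_{L\downarrow0}L^{d-2}\,\bigl|\{z:\dist(z,V)\le L\}\bigr|.
\]
This \emph{modified Weyl--Berry conjecture} predicts that
\begin{equation}\label{WB}
N(\lambda)=\frac{|\Omega|}{4\pi}\lambda
-c\,\Cont(\partial\Omega)\,\lambda^{d/2}+o(\lambda^{d/2}),
\end{equation}
where $c>0$ depends only on $d$. For the Neumann problem one expects the
opposite sign.

The one-dimensional version is a theorem \cite{LP1}. In the plane,
\eqref{WB} cannot hold for all sets \cite{LP2}, and a recent preprint
\cite{CE} gives simply connected counterexamples. The question that
remains is whether it holds for the fractal boundaries that occur
naturally. We answer this question for the Schramm--Loewner evolution
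($\SLE_\kappa$) \cite{Sch}, which describes the interfaces of critical
planar models. Let
\[
0<\kappa<8,\qquad a=\frac2\kappa,\qquad d=1+\frac\kappa8 .
\]
The curve has dimension $d$, so each dimension in $(1,2)$ occurs exactly
once. Lawler and Rezaei \cite{LR} proved that its Minkowski content exists
and is the natural parameterization.

Fix a bounded simply connected Lipschitz domain $D$ and distinct points
$w_1,w_2\in\partial D$. Let $\gamma$ be chordal $\SLE_\kappa$ from $w_1$
to $w_2$ in $D$, and let $\Omega$ be the union of the components of
$D\setminus\gamma$ lying to the left of $\gamma$. For $\kappa\le4$ this is
a Jordan domain. We write $N_\Dir$ and $N_\Neu$ for the Dirichlet and
Neumann counting functions of $\Omega$.

\begin{theorem}\label{main}
There exist $\beta>0$ and $c_\Dir,c_\Neu\in(0,\infty)$, depending only on
$\kappa$, such that almost surely $0<\Cont(\gamma)<\infty$ and the
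following hold as $\lambda\to\infty$.
\begin{itemize}
\item If $0<\kappa<8$, then
\[
N_\Dir(\lambda)=\frac{|\Omega|}{4\pi}\lambda
-c_\Dir\Cont(\gamma)\,\lambda^{d/2}+O(\lambda^{d/2-\beta}).
\]
\item If $0<\kappa<4$, then the Neumann spectrum of $\Omega$ is discrete
and
\[
N_\Neu(\lambda)=\frac{|\Omega|}{4\pi}\lambda
+c_\Neu\Cont(\gamma)\,\lambda^{d/2}+O(\lambda^{d/2-\beta}).
\]
\end{itemize}
The implied constants are random.
\end{theorem}

Since $d$ determines $\kappa$, the coefficients depend only on the
dimension, as \eqref{WB} requires. The conjecture is often stated with
the content measured from inside $\Omega$. That content equals
$\Cont(\gamma)/2$ (see the remark in Section~\ref{mainsec}), so this form
holds as well.

The closest earlier results are the following.
\begin{itemize}
\item Lapidus \cite{La} proved that the Dirichlet remainder is
$O(\lambda^{d/2})$ when the upper Minkowski content is finite. Combined
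with \cite{LR}, this was the best estimate known to us for $\Omega$.
Neumann remainder bounds need further assumptions on the boundary; see
\cite{La,NS,KS}.
\item Second terms of the counting function are found in
\cite{FV,LV,MV} for sets assembled from simple pieces. Random fractal
strings are treated in \cite{HL,CCH}. For snowflakes, \cite{FLV,Ch} study
the heat equation, which averages over the spectrum.
\item For $\kappa=2$, Qiao \cite{Q} showed that the rescaled intensity of
small Brownian loops hitting the curve converges locally to a multiple of
the Minkowski content. This is a local statement of heat trace type for
the Dirichlet problem.
\end{itemize}

Theorem~\ref{main} shows that the spectrum of a single sample determines
both $\kappa$ and the natural length of the curve. A Laplace transform
gives two-term expansions of the heat traces. The signs show that
P\'olya's inequalities
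$N_\Dir(\lambda)\le|\Omega|\lambda/4\pi\le N_\Neu(\lambda)$ hold for all
large $\lambda$, in the respective ranges of $\kappa$. Since $\gamma$ has
zero $d$-dimensional Hausdorff measure \cite{Re}, Berry's original
formula fails for these drums even though his exponent is correct.

We do not compute the coefficients or the best $\beta$. We also leave
open the Neumann problem at $\kappa=4$, where the proof of
Lemma~\ref{holder} does not apply. For $\kappa>4$ the set $\Omega$ has
infinitely many components, so $N_\Neu$ is infinite.

\subsection{Outline of the paper}

Section~\ref{prelim} collects facts about the spectral function and about
$\SLE$. It includes a bound on the probability that the curve approaches
a point, leaves, and approaches it again.

In Section~\ref{weylsec} we average $N(k^2)$ over a range of frequencies
of width $k/K$. Because waves travel at finite speed, the averaged
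remainder is the integral over $z\in\Omega$ of a quantity determined by
the domain within distance $K/k$ of $z$. Theorem~\ref{key} is a law of
large numbers for such integrals. Its error is polynomially small and
uniform in the integrand, so $K$ may be a small power of $k$. The
averaging can then be removed, because $d>1$ forces the remainder to be
nearly monotone. Section~\ref{signsec} shows that the coefficients do not
vanish.

Theorem~\ref{key} is proved in Section~\ref{keysec}. The main idea is the
one with which Lawler and Rezaei \cite{LR} constructed the Minkowski
content. Seen from a nearby point, the curve forgets its distant past at
a polynomial rate. Hence two local quantities, suitably normalized, have
almost the same conditional mean, and their difference decorrelates in
space. Our one-point estimate follows their argument with the
quasi-stationary density. For the decorrelation we do not use two-point
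estimates. We approximate the difference by a martingale increment over
one passage of the curve near $z$. Increments belonging to distant points
occupy disjoint time intervals, so they are exactly orthogonal.

\section{Preliminaries}\label{prelim}

\subsection{Notation}

We write $B(z,r)$ for an open disk, $\Disk=B(0,1)$, $\Half$ for the upper
half-plane, and $dA$ for area. For $z$ in an open set $U$, let
$\rho_U(z)=\dist(z,\partial U)$. If $U$ is simply connected, the conformal
radius satisfies $\rho_U\le\crad_U\le4\rho_U$. The Koebe theorems and
Janiszewski's theorem can be found in \cite{Po}.

Constants $c$ are deterministic and may depend on $\kappa$ and
$(D,w_1,w_2)$. Constants $C$ may also depend on the sample of $\gamma$.
The exponent $\alpha\in(0,1]$ depends only on $\kappa$ and may be
decreased from one statement to the next. Since $D$ is Lipschitz, the
$s$-neighborhood of $\partial D$ has area $O(s)$ for $s\le1$, and hence
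\begin{equation}\label{strip}
\int_{\{\rho_D\le s\}}\rho_D^{\,d-2}\,dA\le c\,s^{d-1},\qquad s>0.
\end{equation}

\subsection{The spectral function}

Let $U$ be a bounded open set. Let $H=H_U$ be the self-adjoint operator
of the form $\int_U|\nabla u|^2$ on $H^1_0(U)$ (Dirichlet) or on $H^1(U)$
(Neumann), and let $\Pi$ be its spectral resolution. Put $T=(H+1)^{-1}$.
By interior elliptic regularity, for each $z\in U$ there is $g\in L^2(U)$
such that $(Tv)(z)=\langle v,g\rangle$ for all $v$. Define
\[
\mu_z(d\lambda)=(1+\lambda)^2\langle\Pi(d\lambda)g,g\rangle,\qquad
e(z,\lambda)=\mu_z[0,\lambda).
\]
Then $e(z,\lambda)$ is the supremum of $|u(z)|^2$ over unit vectors in the
range of $\Pi[0,\lambda)$, and $\int_Ue(z,\lambda)\,dA(z)$ is the
dimension $N(\lambda)$ of this range. We use two known facts, each valid
for both boundary conditions.
\begin{itemize}
\item The function $\cos(t\sqrt H)v$ is supported within distance $|t|$ of
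the support of $v$; see, for example, \cite{Si}.
\item With a universal constant \cite[Corollary 3.1]{Sa},
\begin{equation}\label{saf}
\Bigl|e(z,\lambda)-\frac\lambda{4\pi}\Bigr|
\le\frac c{\rho_U(z)}\Bigl(\sqrt\lambda+\frac1{\rho_U(z)}\Bigr).
\end{equation}
\end{itemize}

Very near the boundary we need a better bound than \eqref{saf}. The
quasihyperbolic length of a path in $\Omega$ is $\int|dz|/\rho_\Omega(z)$.
Put
\[
\ell(z)=\log\bigl(2+1/\rho_\Omega(z)\bigr).
\]

\begin{lemma}\label{holder}
Let $\kappa<4$. Almost surely, for each $z_0\in\Omega$ there is $C$ such
that every $z\in\Omega$ is joined to $z_0$ by a path of quasihyperbolic
length at most $C\ell(z)$.
\end{lemma}

\begin{proof}
Parameterize $\gamma$ by the capacity of its image in $\Half$. For
$\kappa\ne4$, the inverse Loewner map at a fixed time is almost surely
H\"older continuous on bounded sets \cite[Theorem 5.2]{RS}. The Riemann
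map of $D$ is also H\"older continuous. So for every integer $n$, the
conformal maps of $\Disk$ onto $D\setminus\gamma[0,n]$ are H\"older
continuous. By reversibility \cite{Zh}, the same holds for the reversed
curve.

It follows that for each $x\in\partial\Omega$ there are $s>0$ and a
conformal map $f:\Disk\to U$, H\"older continuous of some order $h$, with
the following properties: $x\in\partial U$, $f(0)\notin B(x,s)$, and
$\Omega\cap B(x,s)$ is a union of components of $U\cap B(x,s)$.

Let $z=f(t\xi)\in\Omega\cap B(x,s/4)$, with $|\xi|=1$ and $0<t<1$. Follow
the image of the radius toward $f(0)$ until it first meets
$\partial B(x,s/2)$, at $z'=f(t'\xi)$. This path lies in $\Omega$, and
$\rho_\Omega=\rho_U$ on it. By Koebe's theorem its quasihyperbolic length
is at most $c\log(2/(1-t))$. This is at most $C\ell(z)$, because
$\rho_U(z)\le C(1-t)^h$. Moreover $s/4\le|z-z'|\le C(1-t')^h$, so
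$\rho_\Omega(z')=\rho_U(z')$ is bounded below. Thus $z'$ lies in a compact
subset of $\Omega$ that does not depend on $z$. We finish by covering
$\partial\Omega$ with finitely many of the disks $B(x,s/4)$.
\end{proof}

\begin{lemma}\label{pointwise}
In both cases of Theorem~\ref{main}, almost surely
$e(z,\lambda)\le C\lambda\,\ell(z)^2$ for all $z\in\Omega$ and
$\lambda\ge1$.
\end{lemma}

\begin{proof}
The Dirichlet heat kernel at time $1/\lambda$ is at most $\lambda/4\pi$,
which gives $e(z,\lambda)\le c\lambda$.

In the Neumann case, \eqref{saf} lets us assume that
$\rho_\Omega(z)\le\lambda^{-1/2}$. Let $u$ be a unit vector in the range
of $\Pi[0,\lambda)$, so that $\|\nabla u\|_2\le\sqrt\lambda$ and
$\|\Delta u\|_2\le\lambda$. Fix $z_0$. Lemma~\ref{holder} gives points
$z_0,z_1,\dots,z_n=z$ with $n\le C\ell(z)$ and
$|z_{j+1}-z_j|\le\rho_\Omega(z_j)/10$. Let $\bar u_j$ be the mean of $u$
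on $B(z_j,\rho_\Omega(z_j)/2)$. Then $|\bar u_0|\le C$. The Poincar\'e
inequality on $B(z_j,\rho_\Omega(z_j))$ gives
$|\bar u_{j+1}-\bar u_j|\le c\sqrt\lambda$. Green's formula gives
$|u(z)-\bar u_n|\le c\rho_\Omega(z)\|\Delta u\|_2\le c\sqrt\lambda$.
Hence $|u(z)|\le C\sqrt\lambda\,\ell(z)$.
\end{proof}

\subsection{Green's function}

Consider $\SLE_\kappa$ between two prime ends of a bounded simply
connected domain $U$, and let $z\in U$. Let $\theta/\pi$ be the harmonic
measure from $z$ of the counterclockwise arc from the starting point to
the target. The angle $\theta\in(0,\pi)$ determines the configuration up
to conformal equivalence. We write $\Prob_\theta$ for the law of the
curve in $\Disk$ from $1$ to $e^{2i\theta}$, with $z=0$. By
\cite[Proposition 4.3]{LR}, there is $\hat c>0$ such that, uniformly in
the configuration and in $L\le\rho_U(z)/2$,
\begin{equation}\label{green}
\begin{gathered}
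\Prob\{\dist(z,\gamma)\le L\}
=L^{2-d}G_U(z)\bigl[1+O\bigl((L/\rho_U(z))^\alpha\bigr)\bigr],\\
G_U(z)=\hat c\,\crad_U(z)^{d-2}\sin^{4a-1}\theta .
\end{gathered}
\end{equation}
In particular, for all $L>0$,
\begin{equation}\label{upper}
\Prob\{\dist(z,\gamma)\le L\}\le c\,(L/\rho_U(z))^{2-d}.
\end{equation}

Under $\Prob_\theta$, parameterize the curve so that the remaining domain
has conformal radius $e^{-t}$ at the origin. Let $\theta_t$ be the angle
at time $t$. It reaches $\{0,\pi\}$ at a finite time $\zeta$, and
$e^{-\zeta}$ is the conformal radius of the component of
$\Disk\setminus\gamma$ containing $0$. Let $\psi(\phi)=\frac12\sin\phi$ and
$\Prob_\psi=\int_0^\pi\Prob_\theta\,\psi(\theta)\,d\theta$. It is shown in
\cite[Section 4.2]{LR} that, for some $c_*>0$,
\begin{align}
\Prob_\psi\{\zeta>t,\ \theta_t\in d\phi\}
&=e^{(d-2)t}\psi(\phi)\,d\phi,\qquad t\ge0,\label{qs}\\
\Prob_\theta\{\zeta>t,\ \theta_t\in d\phi\}
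&=c_*\sin^{4a-1}\theta\;e^{(d-2)t}\psi(\phi)
\bigl[1+O(e^{-\alpha t})\bigr]d\phi,\qquad t\ge1.\label{mix}
\end{align}

Let $I_z$ be the indicator of the event that $z$ lies to the left of
$\gamma$. Schramm \cite{Sch2} showed that almost surely $I_0=1$ if and
only if $\theta_\zeta=0$, and that $\Prob_\theta\{I_0=1\}$ is proportional
to $\int_\theta^\pi\sin^{4a-2}\phi\,d\phi$. Using \eqref{mix} for a fixed
large $t$, we get
\begin{equation}\label{side}
\E_\theta\bigl|I_0-\E_\theta I_0\bigr|\le c\sin^{4a-1}\theta
\le c'\,\Prob_\theta\{\zeta>2\}.
\end{equation}

\subsection{Return estimates}

We quote two more results from \cite{LR}. In each, $\tau(r)$ is the first
time that the curve comes within distance $r$ of the marked point.
\begin{itemize}
\item \cite[Lemma 4.4]{LR}. If $r_1<r_2<r_3<1$ and $r_1\le e^{-3}$, then
\begin{equation}\label{inward}
\Prob_\theta\bigl\{\tau(r_1)<\infty,\
\gamma[\tau(r_2),\tau(r_1)]\not\subset B(0,r_3)\bigr\}
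\le c\,r_1^{2-d}\Bigl(\frac{r_1}{r_2}+\frac{r_2}{r_3}\Bigr)^{\alpha}.
\end{equation}
\item \cite[Corollary 2.8]{LR}. Let $\gamma$ run from $0$ to $\infty$ in
$\Half$. Let $\operatorname{Im}z=1$ and $r_1<r_2<1$, and suppose that
$\tau=\tau(r_1)<\infty$. Let $\Half_\tau$ be the unbounded component of
$\Half\setminus\gamma[0,\tau]$. There is a crosscut
$l\subset\partial B(z,r_2)$ of $\Half_\tau$, determined by
$\gamma[0,\tau]$ and separating $z$ from infinity, such that the first
time $\sigma\ge\tau$ with $\gamma(\sigma)\in\bar l$ satisfies
\begin{equation}\label{outward}
\Prob\bigl\{\gamma[\sigma,\infty)\cap\overline{B(z,r_1)}\ne\emptyset
\bigm|\gamma[0,\tau]\bigr\}\le c\,(r_1/r_2)^\alpha .
\end{equation}
\end{itemize}
We combine these into a statement about Euclidean distances alone. Let
$E(z;r,R)$ be the event that there are times $t_1<t_2<t_3$ with
\[
|\gamma(t_1)-z|\le r,\qquad|\gamma(t_2)-z|\ge R,\qquad|\gamma(t_3)-z|\le r.
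\]

\begin{lemma}\label{return}
For the curve in $D$ and $0<r<R\le\rho_D(z)$,
\[
\Prob[E(z;r,R)]\le c\,(r/\rho_D(z))^{2-d}\,(r/R)^\alpha .
\]
\end{lemma}

\begin{proof}
Map $(D,z)$ conformally to $(\Disk,0)$. By the Schwarz lemma and Koebe's
theorem, the event is carried into
$E(0;r/\rho_D(z),R/(16\rho_D(z)))$. In view of \eqref{upper}, it is enough
to prove that $\Prob_\theta[E(0;r,R)]\le cr^{2-d}(r/R)^\alpha$ when
$100r\le R\le1/2$.

Let $M:\Disk\to\Half$ be the M\"obius map with $M(1)=0$,
$M(e^{2i\theta})=\infty$ and $\operatorname{Im}M(0)=1$. We now write
$z=M(0)$ and identify the curve with its image. For $|w|\le1/2$ we have
$\frac43|w|\le|M(w)-z|\le4|w|$. Put $s=\sqrt{rR}$ and $W=M(B(0,R/2))$.
Let $\tau'<\tau$ be the hitting times of $\overline{B(z,s)}$ and
$\overline{B(z,4r)}$. Both times lie between the hitting times of
$M(\overline{B(0,s)})$ and $M(\overline{B(0,r)})$. Take $l$ and $\sigma$
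as in \eqref{outward}, with radii $4r$ and $s$.

By \eqref{upper}, \eqref{inward} and \eqref{outward}, outside an event of
probability $cr^{2-d}(r/R)^{\alpha/2}$, the event $E(0;r,R)$ implies both
\begin{equation}\label{good}
\gamma[\tau',\tau]\subset W\qquad\text{and}\qquad
\gamma[\sigma,\infty)\cap\overline{B(z,4r)}=\emptyset .
\end{equation}
We show that \eqref{good} rules out $E(0;r,R)$. Consider the closed
subsets of the sphere
\[
V_1=(\widehat\C\setminus\Half)\cup\gamma[0,\tau],\qquad
V_2=\gamma[\tau',\tau]\cup\bar l\subset W .
\]
Since $\gamma[0,\tau')$ avoids $\overline{B(z,s)}$, their intersection is
the connected set $\gamma[\tau',\tau]$. Neither set separates a point of
$\Half_\tau\setminus W$ from the distant points of $\Half$. By
Janiszewski's theorem, their union does not either. So the bounded
component of $\Half_\tau\setminus l$ is contained in $W$. This component
contains $B(z,4r)$, and the curve stays in its closure during
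$[\tau,\sigma]$. Hence $\gamma[\tau,\sigma]\subset\overline W$. All visits
to $M(\overline{B(0,r)})$ take place during $[\tau,\sigma]$, so
$E(0;r,R)$ does not occur.
\end{proof}

\section{The two-term law}\label{weylsec}

\subsection{Main estimate}\label{mainsec}

\begin{definition}
An \emph{observable} is a measurable function $F(U,z)\in[-1,1]$ of a
bounded open set $U$ and a point $z\in U$, invariant under translations
and rotations, with the following properties.
\begin{itemize}
\item[(i)] $F(U,z)$ depends only on $z$ and the component of
$U\cap B(z,1)$ containing $z$. It vanishes if $B(z,1)\subset U$.
\item[(ii)] If $U\subset B(z,2)$ and $f$ is conformal on $B(z,2)$ with
$|f'-1|\le\delta\le1/4$, then $|F(f(U),f(z))-F(U,z)|\le\delta$.
\end{itemize}
\end{definition}

We write $F_L(U,z)=F(U/L,z/L)$ and
\[
J_L(z)=L^{d-2}\,1\{\dist(z,\gamma)\le L\},\qquad
\Theta_L=\int_DJ_L\,dA .
\]
The probabilistic part of the argument is the next theorem, which is
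proved in Section~\ref{keysec}.

\begin{theorem}\label{key}
Let $\kappa<8$. Almost surely $\Theta=\Cont(\gamma)$ exists and lies in
$(0,\infty)$. There are $\beta_0=\beta_0(\kappa)>0$ and $c<\infty$ such
that for every observable $F$ and every $0<L\le1$,
\[
\E|\Theta_L-\Theta|\le cL^{\beta_0},\qquad
\E\Bigl|L^{d-2}\int_\Omega F_L(\Omega,z)\,dA(z)-m(F)\,\Theta\Bigr|
\le cL^{\beta_0}.
\]
The number $m(F)$ depends only on $F$ and $\kappa$.
\end{theorem}

\begin{remark}
If $h$ is Lipschitz and vanishes on $[1,\infty)$, then a small multiple of
$h(\rho_U(z))$ is an observable. It is invariant under reflections, so the
two sides of $\gamma$ give the same limit, almost surely along geometric
sequences of $L$. Approximating $1_{[0,1]}$ by such functions and using
monotonicity in $L$, we find that
$L^{d-2}|\{z\in\Omega:\rho_\Omega(z)\le L\}|\to\Theta/2$ almost surely.
\end{remark}

\subsection{A spectral observable}

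Fix one of the two boundary conditions. Fix also an even Schwartz
function $\chi\ge0$ of integral one whose Fourier transform is supported
in $[-\frac12,\frac12]$. For $K\ge2$, let
\[
\varphi_K(\lambda)=(1_{[-K,K]}*\chi)(\sqrt\lambda),\qquad
\Psi_K(U,z)=\int_{[0,\infty)}\varphi_K(\lambda)
\Bigl[\mu_z(d\lambda)-\frac{d\lambda}{4\pi}\Bigr].
\]
Let $\omega(s)=\min\{1,(s-1)_+\}$.

\begin{lemma}\label{observable}
There are $c_1,p<\infty$ such that for all $K\ge2$,
\[
F^K(U,z)=c_1^{-1}K^{-p}\,\omega\bigl(K^2\rho_U(z)\bigr)\,\Psi_K(U,z)
\]
is an observable.
\end{lemma}

\begin{proof}
We start with (i). Let $V$ be the component of $U\cap B(z,1)$ containing
$z$, and let $v$ be smooth and supported in a sufficiently small disk
about $z$. For $|t|\le1/2$, the function $\cos(t\sqrt{H_V})v$ vanishes
outside $B(z,3/4)$. Its extension by zero therefore lies in the domain of
$H_U$ and solves the wave equation for $H_U$. By uniqueness it equals
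$\cos(t\sqrt{H_U})v$. The operator $\varphi_K(H)$ is a superposition of
the operators $\cos(t\sqrt H)$ with $|t|\le1/2$. Letting $v$ tend to the
point mass at $z$ gives $\Psi_K(U,z)=\Psi_K(V,z)$. If $V=B(z,1)$, the same
comparison with the whole plane gives $\Psi_K=0$. The cutoff depends only
on $\min\{\rho_U(z),1\}$, so (i) holds.

Let $\Phi(x)=x^{-2}\varphi_K(x^{-1}-1)$, with $\Phi(0)=0$. Then
\[
\int\varphi_K\,d\mu_z=\langle\Phi(T)g,g\rangle .
\]
The function $1_{[-K,K]}*\chi$ is even, and each of its Schwartz seminorms
is bounded by a power of $K$. Hence $\Phi$ extends from $[0,1]$ to a
function supported in $[-1,2]$ with $C^2$ norm at most $cK^{p_1}$, for
some fixed $p_1$. By the Cauchy--Schwarz inequality,
$\int|t\,\widehat\Phi(t)|\,dt\le cK^{p_1}$. For bounded self-adjoint $T'$
we have $\|e^{itT}-e^{itT'}\|\le|t|\,\|T-T'\|$, and therefore
\begin{equation}\label{oplip}
\|\Phi(T)\|\le cK^{p_1},\qquad
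\|\Phi(T)-\Phi(T')\|\le cK^{p_1}\|T-T'\| .
\end{equation}
If $\rho_U(z)\ge K^{-2}/2$, then \eqref{saf} gives
$e(z,\lambda)\le c(\lambda+K^4)$. Hence
\begin{equation}\label{gbound}
\|g\|^2=\int(1+\lambda)^{-2}\mu_z(d\lambda)\le cK^4,\qquad
|\Psi_K(U,z)|\le cK^{p_1+4}.
\end{equation}

Now let $U$ and $f$ be as in (ii). The map $f$ changes distances by a
factor between $1-\delta$ and $1+\delta$. So the two cutoffs differ by
$O(\delta)$, and both vanish unless $\rho_U(z)\ge K^{-2}/2$, which we
assume. Put $w=|f'|^2=1+O(\delta)$. Composition with $f$ preserves the
form domain and the Dirichlet integral. Under the unitary map
$v\mapsto w^{1/2}\,(v\circ f)$ from $L^2(f(U))$ to $L^2(U)$, the operator
$T$ and the vector $g$ belonging to $(f(U),f(z))$ become
\[
T'=w^{1/2}(H_U+w)^{-1}w^{1/2},\qquad
g'=w^{1/2}\bigl[1-(H_U+w)^{-1}(w-1)\bigr]g .
\]
The second formula follows from the resolvent identity
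$(H_U+w)^{-1}=T\,[1-(w-1)(H_U+w)^{-1}]$. Thus $\|T-T'\|\le c\delta$ and
$\|g-g'\|\le c\delta\|g\|$. By \eqref{oplip} and \eqref{gbound},
\[
|\Psi_K(f(U),f(z))-\Psi_K(U,z)|\le cK^{p_1+4}\delta .
\]
The lemma follows with $p=p_1+4$ and $c_1$ large.
\end{proof}

\subsection{Counting eigenvalues}

We treat both cases of Theorem~\ref{main} together. By Theorem~\ref{key},
almost surely
\begin{equation}\label{tube}
|\{z\in\Omega:\rho_\Omega(z)\le s\}|\le Cs^{2-d},\qquad s>0 .
\end{equation}
Summing over dyadic layers and using $1<d<2$, we get
\begin{equation}\label{layers}
\int_{\{\rho_\Omega\le s\}}\ell^2\,dA\le Cs^{2-d}\log^2(2+1/s),\qquad
\int_{\{\rho_\Omega>s\}}\frac{dA}{\rho_\Omega}\le Cs^{1-d}.
\end{equation}
Lemma~\ref{pointwise} now shows that $N(\lambda)<\infty$ for all
$\lambda$, so the spectrum is discrete. For $k>0$ let
\[
\Rem(k)=N(k^2)-\frac{|\Omega|}{4\pi}k^2
=\int_\Omega\Bigl[e(z,k^2)-\frac{k^2}{4\pi}\Bigr]dA(z),
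\]
and extend $\Rem$ to an odd function.

\begin{lemma}\label{monotone}
Almost surely, for all $k\ge2$, $0<\eta\le1$ and $k\le k'\le(1+\eta)k$,
\[
|\Rem(k)|\le Ck^d\log^2k,\qquad
\Rem(k')\ge\Rem(k)-C\eta^{d-1}k^d .
\]
\end{lemma}

\begin{proof}
Let $s\ge1/k$. By \eqref{saf} and \eqref{layers}, the set
$\{\rho_\Omega>s\}$ contributes at most $Cks^{1-d}$ in absolute value to
each of $\Rem(k)$ and $\Rem(k')$. For the first bound, take $s=1/k$, and
use Lemma~\ref{pointwise} and \eqref{layers} on the rest of $\Omega$. For
the second, take $s=1/(\eta k)$. Since $e(z,\cdot)$ is nondecreasing,
\eqref{tube} shows that $\{\rho_\Omega\le s\}$ contributes at least
$-C\eta k^2s^{2-d}$ to $\Rem(k')-\Rem(k)$. Both $ks^{1-d}$ and
$\eta k^2s^{2-d}$ equal $\eta^{d-1}k^d$.
\end{proof}

\begin{proposition}\label{twoterm}
There are $b\in\mathbb R$ and $\beta>0$, depending only on $\kappa$ and
the boundary condition, such that almost surely
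$\Rem(k)=b\,\Theta\,k^d+O(k^{d-2\beta})$ as $k\to\infty$.
\end{proposition}

\begin{proof}[Proof given Theorem~\ref{key}]
Let $2\le K\le k$ and $L=K/k$. Since $\chi$ is even, for $x\ge0$,
\[
(1_{[-K,K]}*\chi)(x)
=\int\chi(s)\operatorname{sgn}(K+s)\,1\{x<|K+s|\}\,ds .
\]
The spectral function of $\Omega/L$ at $z/L$ is $L^2e(z,\lambda/L^2)$.
These two facts give
\begin{equation}\label{smooth}
\Rem_K(k):=\int\chi(s)\,\Rem\bigl(k(1+s/K)\bigr)\,ds
=L^{-2}\int_\Omega\Psi_K(\Omega/L,z/L)\,dA(z).
\end{equation}
Together with Lemma~\ref{pointwise}, they also give
$L^{-2}|\Psi_K(\Omega/L,z/L)|\le Ck^2\ell(z)^2$.

The cutoff in $F^K_L$ equals one when $\rho_\Omega(z)\ge2/(Kk)$. By
\eqref{layers}, inserting it in \eqref{smooth} costs at most
$Ck^dK^{d-2}\log^2k$. Put $b_K=c_1K^{p-d}m(F^K)$. By Theorem~\ref{key} and
Lemma~\ref{observable}, there are random variables $Y_{K,k}\ge0$ such that
\begin{equation}\label{approx}
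\bigl|k^{-d}\Rem_K(k)-b_K\Theta\bigr|\le CK^{d-2}\log^2k+Y_{K,k},
\qquad\E Y_{K,k}\le cK^p(K/k)^{\beta_0}.
\end{equation}

Fix $q\ge2$ with $(q-1)\beta_0\ge p+3$, and let
$\nu=\frac13\min\{d-1,2-d\}$. From now on $K$ runs through the powers of
two, and $\eta=K^{-1/2}$. Let $\mathcal G_K$ be the set of powers of
$1+\eta$ in $[K^q/2,\,2(2K)^q]$. It has $O(K^{1/2})$ elements, and
$\Prob\{Y_{K,k}>1/K\}\le cK^{-2}$ for each of them. By \eqref{approx} and
the Borel--Cantelli lemma, almost surely for all large $K$,
\begin{equation}\label{grid}
\bigl|k^{-d}\Rem_K(k)-b_K\Theta\bigr|\le CK^{-\nu},
\qquad k\in\mathcal G_K .
\end{equation}
The first bound of Lemma~\ref{monotone} then gives
$|b_K|\Theta\le C\log^2K$.

Let $k\in[K^q,(2K)^q]$ be arbitrary. Choose $k_\pm\in\mathcal G_K$ with
$2\eta k\le\pm(k_\pm-k)\le4\eta k$. Since $\chi$ decays rapidly and
$k\le(2K)^q$, the range $|s|>\sqrt K$ contributes $O(1)$ to
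$\Rem_K(k_\pm)-\Rem(k)$. For $|s|\le\sqrt K$ and $K$ large,
\[
(1-6\eta)k\le k_-(1+s/K)\le k\le k_+(1+s/K)\le(1+6\eta)k .
\]
The second bound of Lemma~\ref{monotone} therefore gives
\[
\Rem_K(k_-)-C\eta^{d-1}k^d\le\Rem(k)\le\Rem_K(k_+)+C\eta^{d-1}k^d .
\]
Using \eqref{grid} and $k_\pm^d=k^d[1+O(\eta)]$, we conclude that
\begin{equation}\label{allk}
\bigl|k^{-d}\Rem(k)-b_K\Theta\bigr|\le CK^{-\nu},
\qquad K^q\le k\le(2K)^q .
\end{equation}

At $k=(2K)^q$ this holds for both $K$ and $2K$. Since $\Theta>0$, any one
sample for which \eqref{allk} holds shows that the deterministic numbers
$b_K$ satisfy $b_K-b_{2K}=O(K^{-\nu})$. Hence $b_K=b+O(K^{-\nu})$ for some
$b$. The $b_K$ do not depend on $(D,w_1,w_2)$, so neither does $b$. The
proposition follows from \eqref{allk} with $2\beta=\nu/q$.
\end{proof}

\subsection{Signs of the coefficients}\label{signsec}

To deduce Theorem~\ref{main} from Proposition~\ref{twoterm}, we must show
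that $b<0$ in the Dirichlet case and $b>0$ in the Neumann case. Let
$Z(t)=\sum_je^{-t\lambda_j}$ be the heat trace of $\Omega$, and put
\[
W(t)=\int_\Omega\int_{\C\setminus\Omega}
\frac{e^{-|z-w|^2/4t}}{4\pi t}\,dA(w)\,dA(z).
\]
The Neumann half of the next lemma keeps track of the loss in Kr\"oger's
plane wave argument \cite{Kr}.

\begin{lemma}\label{gain}
With a universal $c>0$,
\[
\frac{|\Omega|}{4\pi t}-Z_\Dir(t)\ge\frac{W(t/4)}{4\pi t},\qquad
Z_\Neu(t)-\frac{|\Omega|}{4\pi t}\ge\frac{c\,W(t)}t .
\]
In the second inequality the Neumann spectrum is assumed to be discrete.
\end{lemma}

\begin{proof}
The quantity $|\Omega|-4\pi tZ_\Dir(t)$ is the integral over $z\in\Omega$
of the probability that a Brownian bridge from $z$ to $z$, with generator
$\Delta$ and duration $t$, leaves $\Omega$. The probability that its
midpoint lies outside $\Omega$ integrates to $W(t/4)$. This proves the
first inequality.

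For the second we may take $t=1$ by scaling. Let
$e_\xi(z)=e^{i\xi\cdot z}\in H^1(\Omega)$. Its spectral measure $\nu_\xi$
has mass $|\Omega|$ and first moment $|\xi|^2|\Omega|$. Write
$y=\lambda-|\xi|^2$. Plancherel's theorem, applied to each eigenfunction,
gives
\[
Z_\Neu(1)-\frac{|\Omega|}{4\pi}
=\frac1{4\pi^2}\int e^{-|\xi|^2}
\int(e^{-y}-1+y)\,\nu_\xi(d\lambda)\,d\xi .
\]
The integrand is nonnegative, and for $|\xi|\le1$ it is at least
$cy^2/(1+\lambda)$. For $v\in H^1(\Omega)$, the Cauchy--Schwarz inequality
gives
\[
\Bigl|\int_\Omega\bigl(\nabla e_\xi\cdot\nabla\bar v
-|\xi|^2e_\xi\bar v\bigr)dA\Bigr|^2
\le\|v\|_{H^1(\Omega)}^2\int\frac{y^2}{1+\lambda}\,\nu_\xi(d\lambda).
\]
Take $v=e_\xi u$ with $u\in H^1(\C)$ real and $|\xi|\le1$. The left side
becomes $|\int_\Omega\xi\cdot\nabla u\,dA|^2$, and
$\|v\|^2_{H^1(\Omega)}\le2\|u\|^2_{H^1(\C)}$. So the last integral is at
least $\frac12\|\xi\cdot\nabla1_\Omega\|^2_{H^{-1}(\C)}$. Integrating over
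$|\xi|\le1$, we get
\[
Z_\Neu(1)-\frac{|\Omega|}{4\pi}
\ge c\int\frac{|x|^2}{1+|x|^2}\,|\widehat{1_\Omega}(x)|^2\,dx
\ge\frac c2\int(1-e^{-|x|^2})\,|\widehat{1_\Omega}(x)|^2\,dx .
\]
The right side is a positive constant times $W(1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main} given Theorem~\ref{key}]
By Proposition~\ref{twoterm}, almost surely
\[
t^{d/2}\Bigl[Z(t)-\frac{|\Omega|}{4\pi t}\Bigr]
\longrightarrow\Gamma(1+d/2)\,b\,\Theta\qquad\text{as }t\downarrow0 .
\]
Lemma~\ref{gain} shows that $b\le0$ in the Dirichlet case and $b\ge0$ in
the Neumann case. It also shows that if $b=0$, then
$L^{d-2}W(L^2)\to0$ almost surely. We rule this out.

We have $\Prob_\psi\{I_0=1\}=1/2$. The right side of the curve is almost
surely a nonempty open set, by Schramm's formula applied to points
approaching the right boundary arc. So there is $\varepsilon>0$ for which
the following event has $\Prob_\psi$-probability at least $1/4$: the
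origin is on the left, and the right side has area at least $\varepsilon$
inside $B(0,1-\varepsilon)$.

Fix a closed disk $D_0\subset D$ and let $z\in D_0$. Stop $\gamma$ when
the conformal radius at $z$ reaches $\varepsilon^2L$. Map $\Disk$ onto the
remaining domain, sending $0$ to $z$ and $1$ to the tip. By the growth
theorem, the image of $B(0,1-\varepsilon)$ lies in $B(z,L)$. By the
distortion theorem, the derivative of the map has modulus at least $cL$
on that disk. Hence \eqref{mix} and the domain Markov property give
$c_0>0$ such that, for small $L$, the set
\[
V_L=\{z\in\Omega\cap D_0:\ |B(z,L)\setminus\Omega|\ge c_0L^2\}
\]
satisfies $\E|V_L|\ge c_0L^{2-d}$.

On the other hand, $|V_L|\le cW(L^2)$, and $L^{d-2}|V_L|\le\Theta_L$ for
small $L$. Along $L=2^{-n}$ the variables $\Theta_L$ converge in $L^1$, so
they are uniformly integrable. If $b=0$, it follows that
$L^{d-2}\E|V_L|\to0$ along this sequence, which is a contradiction.
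\end{proof}

\section{Proof of Theorem \ref{key}}\label{keysec}

No constant in this section depends on the observable $F$.

\subsection{Some reductions}

For $\SLE_\kappa$ in a domain $U$, let
$X_L(z)=I_z\,F_L(U\setminus\gamma,z)$. When $U=D$, property (i) gives
$\int_\Omega F_L(\Omega,z)\,dA=\int_DX_L\,dA$. The number $m(F)$ is
defined in Proposition~\ref{onepoint} below, and it satisfies
$|m(F)|\le c$. Let $Q$ be either of the random functions
\[
Q(z)=L^{d-2}X_L(z)-m(F)J_L(z),\qquad
Q(z)=J_L(z)-J_{L'}(z)\quad(L/2\le L'\le L).
\]
We will prove that
\begin{equation}\label{goal}
\E\Bigl|\int_DQ(z)\,dA(z)\Bigr|\le cL^{\beta_0}.
\end{equation}

This implies Theorem~\ref{key}. Indeed, the second choice of $Q$, summed
over dyadic scales, shows that $\Theta_L$ has a limit $\Theta$ in $L^1$
with $\E|\Theta_L-\Theta|\le cL^{\beta_0}$. Convergence is then almost
sure along $L=x^n$ for every rational $x\in(0,1)$. Since
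$L^{2-d}\Theta_L$ is monotone in $L$, it is almost sure as
$L\downarrow0$. The part of the $L$-neighborhood of $\gamma$ outside $D$
has area $O(L)$, so $\Theta=\Cont(\gamma)$.

In $\Half$, every nontrivial segment of the curve has positive content
\cite[Theorem 1.1]{LR}. Choose a segment that avoids $\mathbb R$. The
conformal map onto $D$ is bi-Lipschitz near it, so $\Theta>0$. Finally,
the first choice of $Q$ gives the remaining assertion of the theorem.

\subsection{One-point estimate}

The next proof adapts those of Proposition 4.1 and Theorem 4.2 in
\cite{LR}. Property (ii) takes the place of the monotonicity used there.

\begin{proposition}\label{onepoint}
There is $x_0>0$ such that for every observable $F$ there is a number
$m(F)$, with $|m(F)|\le c$, for which the following holds. For
$\SLE_\kappa$ in any bounded simply connected domain $U$, any $z\in U$,
and $x=L/\crad_U(z)\le x_0$,
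\[
\bigl|\E X_L(z)-m(F)\,L^{2-d}G_U(z)\bigr|\le c\,x^{2-d+\alpha}.
\]
\end{proposition}

\begin{proof}
Let $h(\theta,x)=\E_\theta X_x(0)$. By (i) and \eqref{upper},
$|h(\theta,x)|\le cx^{2-d}$.

We first compare $U$ with the disk. Let $f:\Disk\to U$ send $0$ to $z$ and
$1$ to the starting point. After applying a similarity to $U$, we may
assume that $z=0$, $f'(0)=1$ and $L=x$. By the distortion theorem there
is a universal $y_0\le1/8$ such that $|f'-1|\le cx\le1/4$ on $B(0,2x)$
whenever $x\le y_0$. In particular, $f(B(0,2x))\supset B(0,x)$.

Let $V$ be the complement of the curve in $\Disk$. By (i), neither
$F_x(V,0)$ nor $F_x(f(V),0)$ changes if $V$ is replaced by
$V\cap B(0,2x)$. By (ii) they differ by at most $cx$, and both vanish
unless the curve meets $B(0,2x)$. The side of the origin is preserved by
$f$. Hence, by \eqref{upper},
\begin{equation}\label{todisk}
|\E X_L(z)-h(\theta,x)|\le c\,x^{3-d},\qquad x\le y_0 .
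\end{equation}

Now let $x\le y\le y_0$ and $t=\log(y/x)$. If $\zeta\le t$, the final
component of the origin has conformal radius at least $x/y\ge8x$. It then
contains $B(0,x)$, so $X_x(0)=0$. If $\zeta>t$, we apply the domain Markov
property at time $t$ and use \eqref{todisk} in the remaining domain. This
gives
\begin{equation}\label{markov}
h(\theta,x)=\E_\theta\bigl[h(\theta_t,y)+O(y^{3-d});\ \zeta>t\bigr].
\end{equation}

Put $\bar h(x)=x^{d-2}\int_0^\pi h(\theta,x)\psi(\theta)\,d\theta$. By
\eqref{qs} and \eqref{markov}, $\bar h(x)=\bar h(y)+O(y)$ for all
$x\le y$. So $\bar h$ has a limit $\bar h(0)$, with $|\bar h(0)|\le c$ and
$\bar h(y)=\bar h(0)+O(y)$. Taking $y=\sqrt x$ in \eqref{markov} and using
\eqref{mix}, we get, for $x\le x_0:=y_0^2$,
\[
h(\theta,x)=c_*\sin^{4a-1}\theta\;x^{2-d}
\bigl[\bar h(0)+O(x^{\alpha/2})\bigr].
\]
With \eqref{todisk}, this proves the proposition for
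$m(F)=c_*\bar h(0)/\hat c$, after decreasing $\alpha$.
\end{proof}

\subsection{Proof of (\ref{goal})}

Write $\rho=\rho_D$. We have $|Q(z)|\le cL^{d-2}$. If $\rho(z)>L$, then
$Q(z)=0$ unless $\dist(z,\gamma)\le L$. By \eqref{upper}, for every
$z\in D$,
\begin{equation}\label{moments}
\E|Q(z)|\le c\rho(z)^{d-2},\qquad
\E[Q(z)^2]\le cL^{d-2}\rho(z)^{d-2}.
\end{equation}
In particular we may assume that $L$ is small. Fix $\alpha\le1$ for which
\eqref{green}, Lemma~\ref{return} and Proposition~\ref{onepoint} hold, and
set
\[
u=\alpha/8,\qquad r=L^{1-u},\qquad R=L^{1/2},\qquad
D'=\{z\in D:\rho(z)>R\}.
\]
By \eqref{strip} and \eqref{moments}, the set $D\setminus D'$ contributes
at most $cL^{(d-1)/2}$ to \eqref{goal}.

Let $(\F_t)$ be the filtration of the curve in the capacity
parameterization. For $z\in D'$, define the stopping times
\[
S_z=\inf\{t:|\gamma(t)-z|\le r\},\qquad
T_z=\inf\{t\ge S_z:|\gamma(t)-z|\ge R\}.
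\]
They are either both finite or both infinite. We write $Q=Q_1+Q_2+Q_3$,
where
\begin{align*}
Q_1(z)&=\E[Q(z)\mid\F_{S_z}],\\
Q_2(z)&=\E[Q(z)\mid\F_{T_z}]-\E[Q(z)\mid\F_{S_z}],\\
Q_3(z)&=Q(z)-\E[Q(z)\mid\F_{T_z}].
\end{align*}
The domain Markov property provides versions that are measurable in $z$.
All three terms vanish on $\{S_z=\infty\}$.

\smallskip
\emph{The term $Q_1$.}
On $\{S_z<\infty\}$, the point $z$ lies in the remaining domain at time
$S_z$, at distance $r$ from its boundary. Apply \eqref{green} and
Proposition~\ref{onepoint} in that domain. The leading terms cancel, so
$|Q_1(z)|\le cr^{d-2}(L/r)^\alpha$. By \eqref{upper},
\begin{equation}\label{Q1}
\E|Q_1(z)|\le c\rho(z)^{d-2}L^{\alpha u}.
\end{equation}

\smallskip
\emph{The term $Q_2$.}
During $[S_z,T_z]$ the curve stays in $\overline{B(z,R)}$. If $|z-w|>2R$
and $S_z,S_w<\infty$, the intervals $[S_z,T_z]$ and $[S_w,T_w]$ are
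therefore disjoint. So for $|z-w|>2R$,
\[
Q_2(z)Q_2(w)=Q_2(z)1\{T_z<S_w\}\,Q_2(w)+Q_2(w)1\{T_w<S_z\}\,Q_2(z).
\]
The variable $Q_2(z)1\{T_z<S_w\}$ is $\F_{S_w}$-measurable, while
$\E[Q_2(w)\mid\F_{S_w}]=0$. The first product thus has mean zero, and by
symmetry so does the second.

For $|z-w|\le2R$ we use $2|Q_2(z)Q_2(w)|\le Q_2(z)^2+Q_2(w)^2$ and
$\E[Q_2(z)^2]\le\E[Q(z)^2]$. By \eqref{moments} and \eqref{strip},
\begin{equation}\label{Q2}
\E\Bigl[\Bigl(\int_{D'}Q_2\,dA\Bigr)^2\Bigr]
\le cR^2L^{d-2}\int_D\rho^{d-2}\,dA\le cL^{d-1}.
\end{equation}

\smallskip
\emph{The term $Q_3$.}
Let $E_z=E(z;r,R)$ and $\bar I_z=\E[I_z\mid\F_{T_z}]$. We claim that
\begin{equation}\label{sideknown}
\E\bigl[|I_z-\bar I_z|;\ S_z<\infty\bigr]\le c\,\Prob(E_z).
\end{equation}
If $z$ has been separated from $w_2$ by time $T_z$, then $I_z=\bar I_z$.
Otherwise \eqref{side} bounds $\E[\,|I_z-\bar I_z|\mid\F_{T_z}]$ by a
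constant times the conditional probability that the conformal radius at
$z$ later decreases by a factor $e^2$. Since $e^2>4$, such a decrease
strictly reduces the distance from $z$ to the boundary, which is already
at most $r$. The curve then enters $B(z,r)$ after $T_z$, so $E_z$ occurs.
This proves \eqref{sideknown}.

Define $\widetilde Q(z)$ by the formula for $Q(z)$, with $I_z$ replaced by
$\bar I_z$ and the trace $\gamma$ replaced by $\gamma[0,T_z]$. This
variable is $\F_{T_z}$-measurable, is bounded by $cL^{d-2}$, and vanishes
on $\{S_z=\infty\}$. Off $E_z$, the sets $\gamma$ and $\gamma[0,T_z]$ have
the same intersection with $\overline{B(z,L)}$. By (i) and
\eqref{sideknown},
\[
\E|Q_3(z)|\le2\,\E|Q(z)-\widetilde Q(z)|\le cL^{d-2}\,\Prob(E_z).
\]
Lemma~\ref{return} now gives
\begin{equation}\label{Q3}
\E|Q_3(z)|\le c\rho(z)^{d-2}(r/L)^{2-d}(r/R)^\alpha
\le c\rho(z)^{d-2}L^{-u+\alpha(1/2-u)}
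\le c\rho(z)^{d-2}L^{\alpha/4}.
\end{equation}

We integrate \eqref{Q1} and \eqref{Q3} over $D'$ using \eqref{strip}, and
apply the Cauchy--Schwarz inequality to \eqref{Q2}. This proves
\eqref{goal} with $\beta_0=\min\{\alpha^2/8,(d-1)/2\}$, and completes the
proofs of Theorems~\ref{key} and~\ref{main}.\qed

\begin{thebibliography}{99}

\bibitem{Be} M. V. Berry, Distribution of modes in fractal resonators, in
\emph{Structural Stability in Physics}, Springer, 1979, 51--53.

\bibitem{BC} J. Brossard and R. Carmona, Can one hear the dimension of a
fractal? \emph{Comm. Math. Phys.} \textbf{104} (1986), 103--122.

\bibitem{Ch} P. H. A. Charmoy, Heat content asymptotics of some random
Koch type snowflakes, arXiv:1403.1811.

\bibitem{CCH} P. H. A. Charmoy, D. A. Croydon and B. M. Hambly, Central
limit theorems for the spectra of classes of random fractals,
arXiv:1503.06028.

\bibitem{CE} Counterexamples to the modified Weyl--Berry conjecture on
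simply connected fractal drums, preprint (2026), arXiv:2612.17027.

\bibitem{FLV} J. Fleckinger, M. Levitin and D. Vassiliev, Heat equation on
the triadic von Koch snowflake: asymptotic and numerical analysis,
\emph{Proc. London Math. Soc.} \textbf{71} (1995), 372--396.

\bibitem{FV} J. Fleckinger-Pell\'e and D. G. Vassiliev, An example of a
two-term asymptotics for the ``counting function'' of a fractal drum,
\emph{Trans. Amer. Math. Soc.} \textbf{337} (1993), 99--116.

\bibitem{HL} B. M. Hambly and M. L. Lapidus, Random fractal strings: their
zeta functions, complex dimensions and spectral asymptotics,
\emph{Trans. Amer. Math. Soc.} \textbf{358} (2006), 285--314.

\bibitem{KS} S. Kombrink and L. Schmidt, Eigenvalue counting functions and
parallel volumes for examples of fractal sprays generated by the Koch
snowflake, arXiv:2312.12331.

\bibitem{Kr} P. Kr\"oger, Upper bounds for the Neumann eigenvalues on a
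bounded domain in Euclidean space, \emph{J. Funct. Anal.} \textbf{106}
(1992), 353--357.

\bibitem{La} M. L. Lapidus, Fractal drum, inverse spectral problems for
elliptic operators and a partial resolution of the Weyl--Berry conjecture,
\emph{Trans. Amer. Math. Soc.} \textbf{325} (1991), 465--529.

\bibitem{LP1} M. L. Lapidus and C. Pomerance, The Riemann zeta-function
and the one-dimensional Weyl--Berry conjecture for fractal drums,
\emph{Proc. London Math. Soc.} \textbf{66} (1993), 41--69.

\bibitem{LP2} M. L. Lapidus and C. Pomerance, Counterexamples to the
modified Weyl--Berry conjecture on fractal drums, \emph{Math. Proc.
Cambridge Philos. Soc.} \textbf{119} (1996), 167--178.

\bibitem{LR} G. F. Lawler and M. A. Rezaei, Minkowski content and natural
parameterization for the Schramm--Loewner evolution, \emph{Ann. Probab.}
\textbf{43} (2015), 1082--1120.

\bibitem{LV} M. Levitin and D. Vassiliev, Spectral asymptotics, renewal
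theorem, and the Berry conjecture for a class of fractals, \emph{Proc.
London Math. Soc.} \textbf{72} (1996), 188--214.

\bibitem{MV} S. Molchanov and B. Vainberg, On spectral asymptotics for
domains with fractal boundaries, \emph{Comm. Math. Phys.} \textbf{183}
(1997), 85--117.

\bibitem{NS} Yu. Netrusov and Yu. Safarov, Weyl asymptotic formula for the
Laplacian on domains with rough boundaries, \emph{Comm. Math. Phys.}
\textbf{253} (2005), 481--509.

\bibitem{Po} Ch. Pommerenke, \emph{Boundary Behaviour of Conformal Maps},
Springer, 1992.

\bibitem{Q} Z. Qiao, Small Brownian loops hitting $\SLE_2$: an exact
natural-content limit, arXiv:2607.26439.

\bibitem{Re} M. A. Rezaei, Hausdorff measure of SLE curves,
\emph{Stochastic Process. Appl.} \textbf{128} (2018), 884--896.

\bibitem{RS} S. Rohde and O. Schramm, Basic properties of SLE,
\emph{Ann. of Math.} \textbf{161} (2005), 883--924.

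\bibitem{Sa} Yu. Safarov, Fourier Tauberian theorems and applications,
\emph{J. Funct. Anal.} \textbf{185} (2001), 111--128.

\bibitem{Sch} O. Schramm, Scaling limits of loop-erased random walks and
uniform spanning trees, \emph{Israel J. Math.} \textbf{118} (2000),
221--288.

\bibitem{Sch2} O. Schramm, A percolation formula, \emph{Electron. Comm.
Probab.} \textbf{6} (2001), 115--120.

\bibitem{Si} A. Sikora, Riesz transform, Gaussian bounds and the method of
wave equation, \emph{Math. Z.} \textbf{247} (2004), 643--662.

\bibitem{Zh} D. Zhan, Reversibility of chordal SLE, \emph{Ann. Probab.}
\textbf{36} (2008), 1472--1494.

\end{thebibliography}

\end{document}
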